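\documentclass[11pt,a4paper]{article}

\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\hw}{\widehat w}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\ord}{ord}

\title{How many unit distances can $n$ points determine\\ in the $\ell_p$ plane?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $p>1$, and let $U_p(n)$ be the largest number of pairs at distance one
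among $n$ points of the plane with the $\ell_p$ norm.  Is $U_p(n)$ nearly
linear?  For $p=2$ this was Erd\H{o}s's conjecture, now disproved.  For other
$p$ the known bounds are those valid for every strictly convex norm, of orders
$n\log n$ and $n^{4/3}$.  Nearly linear bounds are known for typical norms, but
their proofs deform the unit circle with unboundedly many parameters and do not
apply to a one-parameter family.  We show that
$U_p(n)=O(n\log n\,\log\log n)$ for all but countably many $p$, with an
absolute constant.  This is sharp up to a triple logarithm: we also show that
$U_p(n)=\Omega(n\log n\,\log\log n/\log\log\log n)$ for every $p>1$.  For the
same exponents as in the upper bound we determine the order of magnitude in the
distinct distances problem, even in its pinned form: among any $n$ points, some
point has more than $n/2^{15}$ different distances to the others.
\end{abstract}

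\section{Introduction}
\label{sec:intro}

\subsection{The problem}

For $p>1$ give $\R^2$ the norm $\norm{(x,y)}_p:=(|x|^p+|y|^p)^{1/p}$, and put
\begin{align*}
  U_p(n)&:=\max_{|P|=n}\#\bigl\{\{a,b\}\subseteq P:\norm{a-b}_p=1\bigr\},\\
  D_p(n)&:=\min_{|P|=n}\#\bigl\{\norm{a-b}_p:a,b\in P,\ a\ne b\bigr\}.
\end{align*}
For $p=2$ these are the unit distance and distinct distances problems of
Erd\H{o}s \cite{Erdos}.  Equally spaced points on a line show that
$U_p(n)\ge n-1$ and $D_p(n)\le n-1$.  We ask how far from linear the two
functions can be.

One expects many equal distances to need an arithmetic accident in the norm, so
that most $p$ should allow few.  The obstacle to a proof is that there is only
one parameter.  A graph with $n^{1+\varepsilon}$ edges, for small
$\varepsilon$, may have no overdetermined subgraph of bounded size, so it is not
enough to exclude small configurations one at a time.  The single number $p$
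has to rule out coincidences among an unbounded number of different unit
vectors.

\subsection{What is already known}

\begin{itemize}[leftmargin=*,itemsep=2pt]
\item \emph{The Euclidean plane.}  Erd\H{o}s conjectured that
  $U_2(n)=n^{1+o(1)}$.  This was disproved in 2026 by a construction of OpenAI
  \cite{OAI}, and Sawin \cite{Sawin} showed that $U_2(n)>n^{1.014}$ for
  arbitrarily large $n$.  Guth and Katz \cite{GK} proved
  $D_2(n)=\Omega(n/\log n)$, and the square grid gives
  $D_2(n)=O(n/\sqrt{\log n})$.
\item \emph{Every strictly convex norm.}  The bound $O(n^{4/3})$ of Spencer,
  Szemer\'edi and Trotter \cite{SST} holds for every such norm, by the proof of
  Sz\'ekely \cite{Szekely}.  Valtr \cite{Valtr} found a norm that attains it.
  Planar images of hypercubes give $\Omega(n\log n)$ unit distances in every
  norm.
\item \emph{Typical norms.}  Matou\v{s}ek \cite{Mat} proved the bound
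  $O(n\log n\,\log\log n)$ for all norms outside a meagre set.  Alon, Buci\'c
  and Sauermann \cite{ABS} improved it to $n\log_2n$ and showed that a typical
  norm has $(1-o(1))n$ distinct distances.  Greilhuber, Schildkraut and Tidor
  \cite{GST} gave a matching lower bound on unit distances.  The $\ell_p$ norms
  form a meagre set, so the results for typical norms say nothing about them.
\item \emph{The $\ell_p$ norms.}  For integers $p\ge3$, AlQady et al.\
  \cite{REU} proved $D_p(n)=\Omega(n^{6/7-\varepsilon})$ for every
  $\varepsilon>0$.  We know of no $p\ne2$ for which an upper bound on $U_p(n)$
  below $O(n^{4/3})$, or a linear lower bound on $D_p(n)$, has been proved.
\end{itemize}

\subsection{What we will show}

We prove two upper bounds (Theorems~\ref{thm:main} and~\ref{thm:lengths}), a
lower bound (Theorem~\ref{thm:lower}), and a statement about the exceptional
exponents (Theorem~\ref{thm:finite}).

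\paragraph{Upper bounds.}  These hold when $p$ is \emph{generic}, in a sense
made precise in Definition~\ref{def:generic}.  By a theorem of Bays, Kirby and
Wilkie \cite{BKW}, all but countably many $p>1$ are generic.

\begin{theorem}[Few unit distances]
\label{thm:main}
If $p>1$ is generic, then for every $n\ge1$
\[
  U_p(n)\;\le\;1000\,n\,\log_2(4n)\,\log_2\log_2(4n).
\]
\end{theorem}

So the bound $n^{1+o(1)}$, which fails for $p=2$, holds for almost every $p$.
The next theorem allows several lengths, which may change from point to point.

\begin{theorem}[Few lengths at each point]
\label{thm:lengths}
Let $p>1$ be generic and let $1\le k\le n$.  Let $G$ be a graph on $n$ points
of $\R^2$ such that the edges at each point have at most $k$ different
$\ell_p$-lengths.  Then $G$ has at most $26\,kn\,\bigl(\log_2(4n/k)\bigr)^2$
edges.
\end{theorem}

\begin{corollary}[Many distinct distances]
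\label{cor:distinct}
Let $p>1$ be generic and let $k\ge1$.  In any finite subset of $\R^2$, fewer
than $2^{15}k$ points have at most $k$ different $\ell_p$-distances to the other
points.  In particular $n/2^{15}<D_p(n)\le n-1$ for $n\ge2$, and the lower
bound is witnessed by the distances from a single point.
\end{corollary}

We have not tried to optimise the constants.

\paragraph{Lower bounds.}  The factor $\log\log n$ in Theorem~\ref{thm:main}
cannot be dropped.

\begin{theorem}[More than a typical norm]
\label{thm:lower}
There is an absolute constant $c>0$ such that, for every $p>1$ and all
$n\ge n_0(p)$,
\[
  U_p(n)\;\ge\;c\,n\log n\,\frac{\log\log n}{\log\log\log n}.
\]
\end{theorem}

Thus for generic $p$ we know $U_p(n)$ to within a factor $O(\log\log\log n)$,
which we have not been able to remove.  Every $\ell_p$ plane has more unit
distances than a typical normed plane, by an unbounded factor.

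\paragraph{Almost every exponent behaves alike.}  No rational number is
generic.  For a given number of points, however, only finitely many exponents
can misbehave.

\begin{theorem}[Finitely many exceptions]
\label{thm:finite}
For each $n$, the bounds of Theorems~\ref{thm:main} and~\ref{thm:lengths} for
$n$ points hold for all but finitely many $p>1$.  In particular they hold for
all sufficiently large integers $p$.
\end{theorem}

\subsection{Method}

The plan resembles, and takes the notion of a witness from, the work of Lester and S{\o}rensen \cite{LS} on sorted
projections, which develops arguments of Matou\v{s}ek,
P\v{r}\'{\i}v\v{e}tiv\'{y} and \v{S}kovro\v{n} \cite{MPS} and of Hair and Sahai
\cite{HS}; Matou\v{s}ek \cite{Mat} followed the same plan for typical norms.
Coincidences are recorded in a graph whose edges are equations.  Genericity
allows these equations to be examined at a degenerate \emph{witness}, where
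they decouple.  A combinatorial argument then limits the graph to roughly
logarithmic degree.  In \cite{LS} the witness puts each block of directions on
a coordinate axis, which needs free parameters for every direction.  With one
parameter, both halves of our proof work differently.
\begin{itemize}[leftmargin=*,itemsep=2pt]
\item \emph{Rigidity} (Section~\ref{sec:rigidity}).  An edge whose coordinate
  differences are $x$ and $y$ and whose length is $z$ satisfies $x^p+y^p=z^p$.
  Our witness is a pair of valuations: $v$ sees the coordinates, and $w$ sees
  their $p$-th powers.  For generic $p$ they can be chosen so that $v(x)$ and
  $w(x^p)$ together determine $x$.  Under $w$ each equation degenerates to one
  of three binomials, which play the part of the coordinate axes.  For two of
  them, $v(x)$ or $v(y)$ pins the edge once an end and the length are given.
\item \emph{Graph theory} (Section~\ref{sec:graphs}).  A halving argument
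  assigns $O(\log n)$ values of $v$ to each point, and this disposes of the
  pinned edges.  The remaining edges form a second graph, coloured by linearly
  independent numbers.  Degree $m$ in that graph forces $2^m$ vertices, and we
  play this off against the halving.  These two steps correspond loosely to the
  random choice of colours in \cite{LS}.
\end{itemize}

The use of linearly independent colours to force hypercube-like growth is also
central to \cite{ABS}.  The link between raising to generic powers and the
position of two subvarieties of a torus goes back to Zilber \cite{Zilber}, and
was studied with tropical methods by Gallinaro \cite{Gal}.

\paragraph{Organisation.}  Section~\ref{sec:prelim} states the transcendence
theorem that we use and proves the counting lemmas.
Theorem~\ref{thm:lower} is proved in Section~\ref{sec:lower}, the upper bounds
in Sections~\ref{sec:rigidity} and~\ref{sec:graphs}, and
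Theorem~\ref{thm:finite} in Section~\ref{sec:generic}.
Section~\ref{sec:open} ends with open questions.

\section{Preliminaries}
\label{sec:prelim}

\paragraph{Generic exponents.}  We write $\td$ for transcendence degree over
$\Q$.  Positive reals $\gamma_1,\dots,\gamma_m$ are \emph{multiplicatively
independent} if their logarithms are linearly independent over $\Q$.

\begin{definition}[Generic exponent]
\label{def:generic}
A real number $p>1$ is \emph{generic} if
\[
  \td\Q(\gamma_1,\dots,\gamma_m,\gamma_1^p,\dots,\gamma_m^p)\;\ge\;m
\]
for every $m$ and all multiplicatively independent positive reals
$\gamma_1,\dots,\gamma_m$.
\end{definition}

A real number is \emph{exponentially algebraic} if it is a coordinate of a
nonsingular solution $\xi\in\R^r$ of a system of $r$ equations
$f_i(\xi_1,\dots,\xi_r,e^{\xi_1},\dots,e^{\xi_r})=0$, where the $f_i$ are
polynomials with integer coefficients.  Otherwise it is \emph{exponentially
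transcendental}.  Nonsingular solutions are isolated, so only countably many
numbers are exponentially algebraic.

\begin{theorem}[Bays, Kirby and Wilkie {\cite[Theorem~1.1]{BKW}}]
\label{thm:bkw}
If $p$ is exponentially transcendental and $\gamma_1,\dots,\gamma_m$ are
multiplicatively independent positive reals, then
$\Q(p,\gamma_1,\dots,\gamma_m,\gamma_1^p,\dots,\gamma_m^p)$ has transcendence
degree at least $m$ over $\Q(p)$.
\end{theorem}

Hence all but countably many $p>1$ are generic.

\paragraph{Valuations.}  By a \emph{valuation} on a field $K$ of characteristic
zero we mean a map $v:K\to\R\cup\{\infty\}$ that is infinite only at $0$,
vanishes on $\Q\setminus\{0\}$, and satisfies $v(xy)=v(x)+v(y)$ and
$v(x+y)\ge\min\{v(x),v(y)\}$.  We need two standard facts.
\begin{enumerate}[label=(V\arabic*),leftmargin=*,itemsep=1pt]
\item If a sum of nonzero terms is zero, then the least valuation of a term
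  occurs at least twice.  So nonzero elements with different valuations are
  linearly independent over $\Q$.
\item If $z_1,\dots,z_r\in K$ are algebraically independent over $\Q$ and
  $\theta_1,\dots,\theta_r\in\R$, then some valuation on $K$ has
  $v(z_j)=\theta_j$ for every $j$.  (Complete the $z_j$ to a transcendence
  basis, give a polynomial the least weight of its monomials, and extend to the
  algebraic extension $K$.)
\end{enumerate}

Let $S$ be a finite set, let $\varphi:S\to K$ be any map, and fix a valuation
$v$ on $K$ and a threshold $k\ge1$.  For $a\in S$ and a \emph{level} $t\in\R$,
define the \emph{ball} and the \emph{branch}
\[
  B(a,t):=\{b\in S:v(\varphi(b)-\varphi(a))\ge t\},\qquad
  B^+(a,t):=\{b\in S:v(\varphi(b)-\varphi(a))>t\}.
\]
For fixed $t$ the balls partition $S$, and the branches refine this partition.
Call $t$ \emph{light} at $a$ if $|B(a,t)|>k$ and
$|B^+(a,t)|\le\frac12|B(a,t)|$.  In that case $t$ is light at every element of
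$B^+(a,t)$.  Put
\[
  \delta(a,t):=\log_2\bigl(|B(a,t)|/|B^+(a,t)|\bigr).
\]

\begin{lemma}[Halving]
\label{lem:halving}
Let $N\ge\max\{|S|,k\}$.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
\item At each $a\in S$ there are at most $1+\log_2(N/k)$ light levels, and the
  sum of $\delta(a,t)$ over them is at most $\log_2N$.
\item For all but at most $Nk/2$ of the pairs $\{a,b\}$ with
  $\varphi(a)\ne\varphi(b)$, the level $v(\varphi(a)-\varphi(b))$ is light at
  $a$ or at $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $t_1>\dots>t_h$ be light at $a$.  Then
$B(a,t_i)\subseteq B^+(a,t_{i+1})$, so each of these balls is at least twice as
large as the one before, and $N>2^{h-1}k$.  The same inclusions make the sum of
the $\delta(a,t_i)$ telescope to at most $\log_2|B(a,t_h)|$.

(b) Put $t=v(\varphi(a)-\varphi(b))$.  The branches $B^+(a,t)$ and $B^+(b,t)$
are disjoint subsets of $B(a,t)=B(b,t)$, so one of them is at most half of it.
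The pair can therefore fail only if $|B(a,t)|\le k$.  The balls about $a$ are
nested, so this happens for fewer than $k$ elements $b$.
\end{proof}

\paragraph{Graphs with independent colours.}  The next lemma is a form of the
familiar fact that a subgraph of a hypercube with minimum degree $m$ has at
least $2^m$ vertices.  It allows different vertices to carry the same label.

\begin{lemma}[Counting walks]
\label{lem:walks}
Let $H$ be a bipartite graph with a real label on each vertex.  Colour each
edge by the label of its end in the first part minus the label of its end in
the second part.  Suppose that edges with a common end have different colours,
and that the set of colours is linearly independent over $\Q$.  If $H$ has
minimum degree at least $m$, and $I$ is a set of vertices in one part that all
have the same label, then $|I|\le2^{-m}|V(H)|$.
\end{lemma}

\begin{proof}
For $0\le h\le m$, consider the walks of length $h$ that start in $I$ and
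repeat no colour.  There are at least $|I|\,m!/(m-h)!$ of them.  The label at
the end of such a walk differs from the label of $I$ by an alternating sum of
the colours used.  By linear independence, the last vertex therefore determines
the set of colours, and in particular $h$.  Given also their order, the walk
can be traced backwards in at most one way.  So these walks have at least
$|I|\binom mh$ different last vertices, and no last vertex occurs for two
values of $h$.  Now sum over $h$.
\end{proof}

The \emph{$j$-core} of a graph is its largest subgraph of minimum degree at
least $j$, which may be empty.  Repeatedly deleting a vertex of least degree
gives two more facts.
\begin{enumerate}[label=(C\arabic*),leftmargin=*,itemsep=1pt]
\item A graph on $N$ vertices with empty $m$-core has at most $mN$ edges.
\item If the $j$-core has $c_j$ vertices, the graph has at most
  $\sum_{j\ge1}c_j$ edges.
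\end{enumerate}

\section{Lower bounds}
\label{sec:lower}

We construct many more unit vectors than the rank of the group that they
generate, using the two middle layers of a hypercube.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $m\ge2$ be even.  Put $M:=\lceil pm^2\rceil$, and for $1\le i\le m$ put
$b_i:=M+i$ and $Z_i:=b_i^{-p}$.  Then
\[
  Z_1/Z_m\;\le\;(1+m/M)^p\;\le\;e^{1/m}\;<\;1+2/m .
\]
Let $A$ be the set of sums of $m/2$ different $Z_i$, and let $A'$ be the set of
sums of $m/2+1$ different $Z_i$.  By the last inequality, $\max A<\min A'$.
Join $\sigma\in A$ to $\sigma'\in A'$ if $\sigma'-\sigma$ is one of the $Z_i$.
This bipartite graph has $r_0\le2^m$ vertices and minimum degree at least
$m/2$, so it has at least $r_0m/4$ edges.

\emph{The unit vectors.}  Put $T:=\lfloor2^m/r_0\rfloor$ and $r:=Tr_0$, so that
$2^{m-1}<r\le2^m$.  Choose $c_1,\dots,c_T$ in the interval $(\max A,\min A')$,
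and define
\[
  \xi_{s,\sigma}:=(c_s-\sigma)^{1/p}\quad(\sigma\in A),\qquad
  \eta_{s,\sigma'}:=(\sigma'-c_s)^{1/p}\quad(\sigma'\in A').
\]
If $\sigma'-\sigma=Z_i$, then $b_i(\xi_{s,\sigma},\eta_{s,\sigma'})$ is a unit
vector, because the $p$-th power of its norm is $b_i^p(\sigma'-\sigma)=1$.
There are at least $rm/4$ such triples $(s,\sigma,\sigma')$.

We can choose the $c_s$ so that the $\xi_{s,\sigma}$ are linearly independent
over $\Q$, and so are the $\eta_{s,\sigma'}$.  To see this, take a nontrivial
rational combination of the $\xi_{s,\sigma}$, an index $s$ that occurs in it,
and the largest $\sigma$ that occurs with $s$.  As a function of $c_s$, the
combination is analytic on $(\sigma,\infty)$.  Its derivative is unbounded as
$c_s$ decreases to $\sigma$, since $1/p<1$, so it is not constant on any
interval.  Hence it vanishes only on a null set of $(c_1,\dots,c_T)$.  The same
argument applies to the $\eta_{s,\sigma'}$, and there are countably many
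combinations.

\emph{The points.}  Put $R:=2(M+m)$ and take the points
\[
  \Bigl(\sum_{s,\sigma}n_{s,\sigma}\xi_{s,\sigma},\
  \sum_{s,\sigma'}n_{s,\sigma'}\eta_{s,\sigma'}\Bigr),
\]
where each of the $r$ coefficients ranges over $\{0,\dots,R-1\}$.  These $R^r$
points are distinct.  Adding one of our unit vectors increases two coefficients
by $b_i\le R/2$, so each vector joins at least $R^r/4$ pairs, and different
triples give different pairs.  The number of unit distances is thus at least
$R^r\cdot rm/16\ge R^r\cdot m2^m/32$.

Given a large $n$, take the largest even $m$ for which $R^{2^m}\le n$.  Disjoint
translates of the configuration then account for at least $n/2$ of $n$ points,
so $U_p(n)\ge n\,m2^m/64$.  Once $n$ is large in terms of $p$, the value of $R$
at $m+2$ is at most $m^3$, and the choice of $m$ gives
\[
  2^m\ln2\;\le\;\ln n\;<\;12\cdot2^m\ln m .
\]
So $m=\Theta(\log\log n)$ and $2^m=\Omega(\log n/\log\log\log n)$, with absolute
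constants.
\end{proof}

\section{Upper bounds from algebraic rigidity}
\label{sec:rigidity}

We first turn the inequality of Definition~\ref{def:generic} into a witness.
For $\lambda\in\Z^r$ write $s^\lambda:=s_1^{\lambda_1}\cdots s_r^{\lambda_r}$.
The following lemma is in the spirit of the dimension formula of Draisma, Rau
and Yuen \cite{DRY}, and its last step is a residue argument of the kind used
by Ax \cite{Ax}.

\begin{lemma}[Independent products]
\label{lem:products}
Let $s_1,\dots,s_r,t_1,\dots,t_r$ be nonzero complex numbers such that the
fields $\Q(s_1,\dots,s_r)$ and $\Q(t_1,\dots,t_r)$ are algebraically
independent over $\Q$.  Suppose that
\[
  \td\Q(s^{\lambda_1},\dots,s^{\lambda_m})+
  \td\Q(t^{\lambda_1},\dots,t^{\lambda_m})\;\ge\;m
\]
for every $m$ and all linearly independent $\lambda_1,\dots,\lambda_m\in\Z^r$.
Then the products $z_j:=s_jt_j$ are algebraically independent over $\Q$.
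\end{lemma}

\begin{proof}
Suppose not.  Choose linearly independent $\lambda_1,\dots,\lambda_m$, with $m$
as small as possible, such that $z^{\lambda_1},\dots,z^{\lambda_m}$ are
algebraically dependent.  From now on write $s_j,t_j,z_j$ for
$s^{\lambda_j},t^{\lambda_j},z^{\lambda_j}$, and put
\[
  E:=\Q(z_1,\dots,z_m)\;\subseteq\;L:=\Q(s_1,\dots,s_m,t_1,\dots,t_m).
\]
Then $\td E<m\le\td L$.  We get a contradiction by showing that $L$ is
algebraic over $E$.

In characteristic zero, elements of $E$ are algebraically dependent exactly
when their differentials in $\Omega_{E/\Q}$ are linearly dependent over $E$.
So there is a nonzero $c\in E^m$ with $\sum_jc_j\,dz_j/z_j=0$.  The $c_j$ are
linearly independent over $\Q$.  Otherwise $c$ would be an $E$-linear
combination of $m-1$ linearly independent vectors $\mu_i\in\Z^m$.  The
differentials of the $m-1$ monomials $z^{\mu_i}$ would then be dependent,
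against the choice of $m$.

A transcendence basis of $\Q(s_1,\dots,s_m)$ and one of $\Q(t_1,\dots,t_m)$
together form one of $L$.  So the $ds_j$ and the $dt_j$ span complementary
subspaces of $\Omega_{L/\Q}$.  Since $dz_j/z_j=ds_j/s_j+dt_j/t_j$, the relation
splits into
\begin{equation}
\label{eq:split}
  \sum_jc_j\frac{ds_j}{s_j}=0\qquad\text{and}\qquad
  \sum_jc_j\frac{dt_j}{t_j}=0 .
\end{equation}

Suppose that some $s_i$ is transcendental over $E$.  Complete it to a
transcendence basis of $L$ over $E$, and let $E'$ be generated over $E$ by the
other members of this basis.  Then $L$ is a function field in one variable over
$E'$, and $s_i$ has a zero at some place.  Completing at that place embeds $L$
in a field $\kappa((\tau))$ of Laurent series with $E'\subseteq\kappa$.  Apply
the derivation $d/d\tau$ to the first relation in \eqref{eq:split}, and take
the coefficient of $\tau^{-1}$.  This gives $\sum_jc_j\ord_\tau(s_j)=0$ with
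$\ord_\tau(s_i)>0$, which contradicts the linear independence of the $c_j$.  So
every $s_i$ is algebraic over $E$, and hence so is every $t_i=z_i/s_i$.
\end{proof}

Under multiplication, the positive reals form a vector space over $\Q$.

\begin{lemma}[The witness]
\label{lem:witness}
Let $p$ be generic and let $\Lambda$ be a finite-dimensional subspace of
$\R_{>0}$.  Let $K$ and $K'$ be countable subfields of $\R$ that contain
$\Lambda$ and $\{\gamma^p:\gamma\in\Lambda\}$ respectively.  Then there are
valuations $v$ on $K$ and $w$ on $K'$ such that
$\gamma\mapsto\bigl(v(\gamma),w(\gamma^p)\bigr)$ is injective on $\Lambda$.
\end{lemma}

\begin{proof}
Since $\C$ has uncountable transcendence degree, there is an embedding
$\iota:K'\to\C$ whose image is algebraically independent from $K$ over $\Q$.
Let $\gamma_1,\dots,\gamma_r$ be a basis of $\Lambda$, and put $s_j:=\gamma_j$
and $t_j:=\iota(\gamma_j^p)$.  If $\lambda_1,\dots,\lambda_m$ are linearly
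independent, then the $\gamma^{\lambda_i}$ are multiplicatively independent.
So Definition~\ref{def:generic} gives the hypothesis of
Lemma~\ref{lem:products}, and the $s_jt_j$ are algebraically independent.

By (V2) there is a valuation $\nu$ on $\C$ for which the numbers $\nu(s_jt_j)$
are linearly independent over $\Q$.  Let $v$ be its restriction to $K$, and let
$w:=\nu\circ\iota$.  The map $\gamma\mapsto v(\gamma)+w(\gamma^p)$ is
$\Q$-linear on $\Lambda$ and sends $\gamma_j$ to $\nu(s_jt_j)$, so it is
already injective.
\end{proof}

This is our only use of genericity.  For $p=2$ the lemma fails as soon as
$\Lambda$ contains the number $2$.

\paragraph{Applying the witness.}  For the rest of this section and the next,
$p$ is generic, $G$ is a graph on a set $P$ of $n$ points as in
Theorem~\ref{thm:lengths}, and
\[
  \ell\;:=\;\log_2(4n/k)\;\ge\;2 .
\]
For an edge $e=\{a,b\}$ put $x_e:=|a_1-b_1|$, $y_e:=|a_2-b_2|$ and
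$z_e:=\norm{a-b}_p$, so that
\begin{equation}
\label{eq:edge}
  x_e^p+y_e^p=z_e^p .
\end{equation}
We shall often use the following consequence.
\begin{enumerate}[label=(F),leftmargin=*]
\item Given one end of $e$, the length $z_e$, and one of $x_e$ and $y_e$, there
  are at most four possibilities for $e$.
\end{enumerate}

Call $e$ \emph{oblique} if $x_e$ and $y_e$ are both nonzero.  Let $\Lambda$ be
spanned by the numbers $x_e,y_e,z_e$ of the oblique edges.  Let $K$ be
generated by $\Lambda$ and the coordinates of the points, and let $K'$ be
generated by the $p$-th powers of the elements of $\Lambda$.  Take $v$ and $w$
from Lemma~\ref{lem:witness}, and write $\hw(\gamma):=w(\gamma^p)$.

\begin{definition}[Nodes and hard edges]
\label{def:nodes}
An \emph{$x$-node} is a pair $(a,t)$, with $a\in P$, such that $t$ is light at
$a$ for the map $a\mapsto a_1$, the valuation $v$ and the threshold $k$.  A
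\emph{$y$-node} is defined in the same way from $a\mapsto a_2$, and is regarded
as different from every $x$-node.  We say that $(a,t)$ \emph{sits at} $a$ and
has \emph{level} $t$.

An oblique edge $e$ is \emph{owned} if an $x$-node of level $v(x_e)$ sits at
one of its ends and a $y$-node of level $v(y_e)$ sits at one of its ends.  We
fix two such nodes and call them the nodes of $e$; they may sit at the same
end.  An owned edge is \emph{hard} if $\hw(x_e)=\hw(y_e)$.
\end{definition}

By Lemma~\ref{lem:halving}(a), at most $\ell$ nodes of each kind sit at each
point.

\begin{lemma}[Pinned edges]
\label{lem:pinned}
At most $(3+8\ell)kn$ edges of $G$ are not hard.
\end{lemma}

\begin{proof}
At each point at most $4k$ edges are not oblique, which gives at most $2kn$
such edges.  Lemma~\ref{lem:halving}(b), applied to each coordinate, shows that
at most $kn$ oblique edges are not owned.

Let $e$ be owned but not hard.  By \eqref{eq:edge} and (V1), either
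$\hw(x_e)=\hw(z_e)$ or $\hw(y_e)=\hw(z_e)$.  In the first case, the $x$-node of
$e$ gives $v(x_e)$ and the length gives $\hw(x_e)$, and these determine $x_e$
by Lemma~\ref{lem:witness}.  There are at most $\ell n$ choices for the node,
and then at most $k$ for the length, so (F) allows at most $4k\ell n$ such
edges.  The second case is symmetric.
\end{proof}

Let $U:=\{u\in\Lambda:v(u)=0\}$.  By Lemma~\ref{lem:witness}, $\hw$ is
injective on $U$.

\begin{lemma}[Labels]
\label{lem:labels}
There is a map $g:\R\to\Lambda$ with the following property.  For every hard
edge $e$ there is $u_e\in U$ such that
\[
  x_e=g(v(x_e))\,u_e\qquad\text{and}\qquad y_e=g(v(y_e))\,u_e .
\]
\end{lemma}

\begin{proof}
Choose a $\Q$-linear map $\pi:\R\to U$ with $\pi(\hw(u))=u$ for all $u\in U$.
The linear map $\gamma\mapsto\gamma/\pi(\hw(\gamma))$ of $\Lambda$ sends $U$ to
$1$, so its value depends only on $v(\gamma)$.  Call this value
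$g(v(\gamma))$, and put $g=1$ outside $v(\Lambda)$.  For a hard edge take
$u_e:=\pi(\hw(x_e))=\pi(\hw(y_e))$.
\end{proof}

Give an $x$-node of level $t$ the \emph{label} $g(t)^p$, and give a $y$-node of
level $t$ the label $-g(t)^p$.  The labels lie in $K'$.  Dividing
\eqref{eq:edge} by $u_e^p$ shows that every hard edge satisfies
\begin{equation}
\label{eq:labels}
  (\text{label of its $x$-node})-(\text{label of its $y$-node})
  \;=\;(z_e/u_e)^p .
\end{equation}
Also, $u_e$ and either node of $e$ determine one of $x_e$ and $y_e$.

\section{Upper bounds from graph theory}
\label{sec:graphs}

It remains to count the hard edges.  For Theorem~\ref{thm:lengths} it is enough
to halve a second time, now among the labels.

\begin{proof}[Proof of Theorem~\ref{thm:lengths}]
First consider the hard edges whose two nodes sit at the same point.  There are
at most $\ell^2n$ choices for the nodes, and then at most $k$ for $z_e$.  These
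determine $u_e$ by \eqref{eq:labels}, and hence $x_e$.  By (F) there are at most
$4k\ell^2n$ such edges.

Any other hard edge is determined by its pair of nodes.  Apply
Lemma~\ref{lem:halving} to the set of all nodes, with the labels as $\varphi$,
the valuation $w$, the threshold $k$, and $N=2\ell n$.  Each node has at most
$1+\log_2(2\ell n/k)=\ell+\log_2\ell\le2\ell$ light levels.  By
\eqref{eq:labels}, with at most $k\ell n$ exceptions, the number
$\hw(z_e)-\hw(u_e)$ is light at one of the nodes of $e$.  Choose that node, that
number and $z_e$, in at most $2\ell n\cdot2\ell\cdot k$ ways.  Then $\hw(u_e)$
is known, so $u_e$ is known, and so is one of $x_e$ and $y_e$.  By (F) this
accounts for at most $16k\ell^2n$ edges.

Adding the edges of Lemma~\ref{lem:pinned}, we find at most
$(3+9\ell+20\ell^2)kn$ edges.  This is at most $26\ell^2kn$, as $\ell\ge2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:distinct}]
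Suppose that $q\ge2^{15}k$ points each have at most $k$ different distances to
the others.  Theorem~\ref{thm:lengths}, applied to the complete graph on these
points, gives $q(q-1)/2\le26kq\,(\log_2(4q/k))^2$.  So $t:=q/k$ satisfies
$t\le104\,(\log_2(4t))^2$.  This is false at $t=2^{15}$, because
$104\cdot17^2<2^{15}$.  It is false for all larger $t$ too, because
$t/(\log_2(4t))^2$ increases for $t\ge2$.  The statement about $D_p(n)$ follows
by taking for $k$ the largest number of different distances from one point.
\end{proof}

\paragraph{Specialising to unit distances.}  For $k=1$ the two halvings cost
$(\log n)^2$ together.  We now show that they cannot both be expensive at once.
From here on $G$ is the graph of unit distances on $P$, so $k=1$, $z_e=1$ and
$\ell=\log_2(4n)$.

Divide the hard edges into eight classes.  The class of $e$ records the signs
of the two coordinates of the vector along $e$ that starts at the point where
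its $x$-node sits.  It also records whether the two nodes of $e$ sit at the
same point.  Fix a class, and let $H$ be the bipartite graph on the $x$-nodes
and $y$-nodes in which each edge $e$ of the class joins its two nodes.  Give
this edge the colour $u_e^{-p}$, which is the difference of the labels by
\eqref{eq:labels}.

Within one class, a node and a colour determine $x_e$, $y_e$ and then $e$
itself.  So edges of $H$ with a common end have different colours; in
particular $H$ is simple.  Different colours have different values under $w$,
so they are linearly independent over $\Q$ by (V1).  Thus
Lemma~\ref{lem:walks} applies to every subgraph of $H$.

\begin{definition}[Deep nodes]
\label{def:deep}
An $x$-node of level $t$ is \emph{$m$-deep} if it lies in a subgraph of $H$ of
minimum degree at least $m$ in which every $x$-node has level at least $t$.
Deep $y$-nodes are defined symmetrically.
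\end{definition}

\begin{lemma}[Deep nodes are rare]
\label{lem:deep}
If $m\ge4\log_2\ell$, then at most $10\ell n/m$ of the $x$-nodes are $m$-deep.
The same holds for the $y$-nodes.
\end{lemma}

\begin{proof}
By symmetry we treat only $x$-nodes; balls and branches refer to the first
coordinate.  By Lemma~\ref{lem:halving}(a), at most $2\ell n/m$ of the
$x$-nodes have $\delta(a,t)\ge m/2$.  Sort the remaining $m$-deep $x$-nodes
into groups, putting $(a,t)$ and $(a',t')$ together when $t=t'$ and
$B(a,t)=B(a',t)$.

Consider a group $I$, with level $t$ and ball $B$.  For each member choose a
connected subgraph as in Definition~\ref{def:deep}.  Every edge $e$ of such a
subgraph has $v(x_e)\ge t$, and its two nodes sit at ends of $e$.  So all the
nodes of the subgraph sit in $B$.  The union of these subgraphs therefore has
minimum degree at least $m$ and at most $2\ell|B|$ nodes.  The members of $I$
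share the label $g(t)^p$.  By Lemma~\ref{lem:walks}, for any one member
$(a,t)$,
\[
  |I|\;\le\;2\ell\,2^{-m}|B|\;\le\;2\ell\,2^{-m/2}\,|B^+(a,t)| ,
\]
where the second step uses $\delta(a,t)<m/2$.

For every $a'\in B^+(a,t)$ the pair $(a',t)$ is an $x$-node.  Different groups
give disjoint sets of $x$-nodes in this way, so the sizes $|B^+(a,t)|$, one for
each group, add up to at most $\ell n$.  Using $\ell\le2^{m/4}$ and
$2^{m/4}\ge m/4$, the groups have total size at most
\[
  2\ell^2\,2^{-m/2}\,n\;\le\;2\ell\,2^{-m/4}\,n\;\le\;8\ell n/m .\qedhere
\]
\end{proof}

\begin{lemma}[Cores are small]
\label{lem:core}
If $m\ge4\log_2\ell$, then the $3m$-core of $H$ has at most $40\ell n/m$ nodes.
\end{lemma}

\begin{proof}
Let the core have $N_x$ $x$-nodes and $N_y$ $y$-nodes.  By symmetry assume that
$N_x\ge N_y$.  Let $N_0$ of its $x$-nodes fail to be $m$-deep, and let $J$ be
the subgraph of the core induced by these and all its $y$-nodes.  Then $J$ has
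at least $3mN_0$ edges.  Its $m$-core is empty, since an $x$-node of least
level in that $m$-core would be $m$-deep.  By (C1), $3mN_0\le m(N_0+N_y)$, so
$N_0\le N_y/2\le N_x/2$.  At least half of the $N_x$ nodes are thus $m$-deep.
Lemma~\ref{lem:deep} gives $N_x\le20\ell n/m$, and $N_x+N_y\le2N_x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $c_j$ be the number of nodes in the $j$-core of $H$.  Always
$c_j\le2\ell n$.  Lemma~\ref{lem:walks}, with a single node as $I$, shows that
$c_j=0$ unless $2^j\le2\ell n$.  In particular $c_j=0$ for $j>2\ell$.

Put $m_0:=\lceil4\log_2\ell\rceil$, so that $4\le m_0\le5\log_2\ell$.  For
$j\ge3m_0$ we apply Lemma~\ref{lem:core} with $m=\lfloor j/3\rfloor$.  By (C2),
the number of edges of $H$ is at most
\[
  \sum_{j\ge1}c_j\;\le\;3m_0\cdot2\ell n+3\sum_{m_0\le m\le\ell}\frac{40\ell n}{m}
  \;\le\;30\,\ell n\log_2\ell+120\,\ell n\ln\ell
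  \;\le\;114\,\ell n\log_2\ell .
\]
There are eight classes, and by Lemma~\ref{lem:pinned} at most
$(3+8\ell)n\le10\ell n$ edges are not hard.  So $G$ has at most
$922\,\ell n\log_2\ell$ edges.
\end{proof}

\begin{remark}[Where the double logarithm comes from]
Each point carries about $\log n$ nodes, and Lemma~\ref{lem:deep} has no force
until the degree in $H$ exceeds the logarithm of that number.  The construction
of Section~\ref{sec:lower} lives in this range: its unit vectors have the shape
described in Lemma~\ref{lem:labels}, with $b_i$ in the role of $u_e$, and its
bipartite graph has degree about $\log\log n$.
\end{remark}

\section{Almost every exponent behaves alike}
\label{sec:generic}

We use Wilkie's theorem \cite{Wilkie} that the real exponential field is
o-minimal.  This means that a subset of $\R$ defined by a first-order formula
in $+$, $\cdot$, $<$ and $\exp$ is a finite union of points and intervals.

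\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Fix $n$, and let $E_n$ be the set of $p>1$ for which some set of $n$ points
violates the bound of Theorem~\ref{thm:main} or of Theorem~\ref{thm:lengths}.
There are finitely many graphs on $n$ vertices, and finitely many patterns of
equalities among the lengths of their edges.  Since $x^p=\exp(p\ln x)$ for
$x>0$, the existence of $n$ distinct points that realise a given pattern is a
first-order condition on $p$.  So $E_n$ is a finite union of points and
intervals.  It contains no generic exponent, so it is countable by
Theorem~\ref{thm:bkw}.  Hence it is finite.
\end{proof}

\section{Open questions}
\label{sec:open}

\begin{itemize}[leftmargin=*,itemsep=2pt]
\item Which of Theorems~\ref{thm:main} and~\ref{thm:lower} gives the true order
  of $U_p(n)$ for generic $p$?  The construction loses its triple logarithm
  because $m$ different multipliers $b_i$ need a box of side at least $m$.  Our
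  upper bound does not see this cost.
\item Is $U_p(n)=n^{1+o(1)}$ for every irrational $p>1$, or at least for $p=e$?
  The number $e$ is exponentially algebraic, so Theorem~\ref{thm:bkw} does not
  cover it, and we cannot name a familiar constant to which our theorems
  apply.
\item What happens for a fixed integer $p\ge3$?  Theorem~\ref{thm:finite} gives
  nothing when $p$ is fixed and $n$ grows.
\item Is $D_p(n)=(1-o(1))n$ for generic $p$, as it is for a typical norm
  \cite{ABS}?
\item How many unit distances can there be in three-dimensional $\ell_p$ space,
  for generic $p$?  In four or more dimensions the answer is quadratic for
  every $p$, by the usual construction with two circles in complementary
  coordinate planes.  In three dimensions \eqref{eq:edge} has four terms, and
  the witness no longer reduces it to the cases treated here.
\end{itemize}

\end{document}
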